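# Weak disorder and the integrability of Furstenberg measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\nu$ be the Furstenberg measure of a compactly supported, Zariski dense random walk on a semisimple Lie group of real rank $r$. We prove that if $\nu$ is absolutely continuous, then its density lies in $L^{1+\delta}$ for some $\delta>0$. The corresponding statement for self-similar measures was recently proved by Kittle and Kogler. Our proof treats the density as the partition function of a non-directed polymer, and adapts the renewal and overshoot argument used by Berger, Legrand, Poudevigne-Auboiron and Sabot for the Vertex Reinforced Jump Process. We then consider finitely supported walks on arbitrary Zariski dense discrete subgroups. In rank one, equality between entropy and volume contraction holds exactly when $\nu$ has a bounded density. In higher rank, this equality forces the partition function to grow at most polynomially in $L^{(r+1)/(r-1)}$, which gives an explicit criterion for singularity.

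## 1. Introduction

The Furstenberg measure of a random walk on a semisimple Lie group is the law of its limit flag. Kaimanovich and Le Prince [KL] conjectured that it is singular whenever the step distribution has finite support. Absolutely continuous examples have since been found [BPS, Bou, BQ2, Leq, Kit]. Some of these constructions produce a smooth density, while others conclude only that a density exists.

This paper asks what absolute continuity implies by itself. The same question arises for self-similar measures, where several methods give no information on the density (see for instance [SSS]). In that setting, Kittle and Kogler [KK] have shown that the density always lies in some $L^p$ with $p>1$. We answer the question for Furstenberg measures, in every rank and with no arithmetic or separation assumption.

### 1.1. The random walk and its limit flag

Let $G$ be the identity component of a real semisimple algebraic group without compact factors. Fix a maximal compact subgroup $K$, a Cartan subspace $\mathfrak a$ with closed Weyl chamber $\mathfrak a^+$, and a minimal parabolic subgroup $P=MAN$. Put $r=\dim\mathfrak a$, and let $m$ be the $K$-invariant probability measure on $B=G/P$. Let $\chi$ be the sum of the positive roots, counted with multiplicity. For $G=\mathrm{SL}_d(\mathbb R)$, the space $B$ consists of the full flags of $\mathbb R^d$, we have $r=d-1$, and $\chi(a)=\sum_{i<j}(a_i-a_j)$.

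The Cartan projection $\kappa$ and the Iwasawa cocycle $\sigma$ are defined by $g\in Ke^{\kappa(g)}K$ with $\kappa(g)\in\mathfrak a^+$, and by $gk\in Ke^{\sigma(g,kP)}N$. The Jordan projection is $\Lambda(g)=\lim_n\kappa(g^n)/n$. The density $J_g=d(gm)/dm$ satisfies $J_g(gy)=e^{\chi\sigma(g,y)}$.

Throughout, $\mu$ is a compactly supported probability measure on $G$ whose support generates a Zariski dense subgroup $\Gamma$. Let $(\gamma_i)$ be i.i.d. with law $\mu$, and set $g_n=\gamma_1\cdots\gamma_n$ and $\mathcal F_n=\sigma(\gamma_1,\dots,\gamma_n)$. We write $\mu^n$ for the law of $g_n$.

Almost surely, $g_nm$ converges weakly to a Dirac mass $\delta_X$. The law $\nu$ of $X$ is the *Furstenberg measure*. It is the unique probability measure on $B$ with $\mu*\nu=\nu$ (see [BQ1, Chapter 10]). If $X_n$ is the limit flag built from $(\gamma_{n+i})_{i\ge1}$, we have the renewal formula
$$X=g_nX_n,\qquad X_n\text{ has law }\nu\text{ and is independent of }\mathcal F_n.\tag{1.1}$$

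### 1.2. The partition function

The measure $\mu^n*m$ has density
$$f_n(x)=\mathbb E\Big[\prod_{i=1}^nJ_{\gamma_i}(g_{i-1}^{-1}x)\Big].$$
This is an average over paths of a product of local weights, that is, a polymer partition function. The disorder is the flag $x$, sampled from $m$, and $f_n$ has mean one.

The position of the polymer is $\sigma(g_i,g_i^{-1}x)\in\mathfrak a$. It has a drift but can move backwards, and there are $r-1$ directions transverse to the drift. This dictionary guides the proofs, but they use no result about polymers.

### 1.3. Weak and strong disorder

The absolutely continuous and singular parts of $\nu$ are both stationary. By uniqueness, one of them vanishes. We regard the absolutely continuous case as weak disorder, and then write $f=d\nu/dm$.

Suppose that $\mu$ is finitely supported, and put $c(g,y)=\log\frac{d(g\nu)}{d\nu}(gy)$. The Furstenberg entropy, the Lyapunov vector and the rate of volume contraction are
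$$h=\mathbb E[c(\gamma_1,X_1)],\qquad \lambda=\mathbb E[\sigma(\gamma_1,X_1)],\qquad \ell=\chi(\lambda).$$
When $\Gamma$ is discrete, $h$ is the asymptotic entropy of the walk, and Guivarc'h's inequality gives $h\le\ell$. The strict inequality $h<\ell$ corresponds to very strong disorder.

## 2. Statement of the results

### 2.1. Main results I: integrability above exponent one

**Theorem 2.1.** *If $\nu$ is not singular, there are $\theta>0$ and $C<\infty$ such that $\nu(E)\le C\,m(E)^\theta$ for every Borel set $E\subset B$. In particular, $f\in L^{1+\delta}(m)$ for some $\delta>0$.*

The constants depend only on $G$, on a compact set containing $\operatorname{supp}\mu$, and on a number $\varepsilon>0$ such that $m(E)\le\varepsilon$ implies $\nu(E)\le1/4$. The theorem applies, for example, to the measures of [Kit].

The same proof covers a class of self-affine measures, with arbitrary overlaps.

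**Proposition 2.2.** *Let $\nu=\sum_ip_iS_i\nu$ be the self-affine measure of finitely many contractions $S_i(x)=A_ix+b_i$ of $\mathbb R^d$, with each $A_i$ diagonal and invertible. If $\nu$ is absolutely continuous, its density lies in $L^{1+\delta}$ for some $\delta>0$.*

**Remark 2.3.** In Theorem 2.1, compact support cannot be weakened to a finite first moment. Take $\mu=\frac12\mu_0+\eta$, where $\mu_0$ is a compactly supported left-$K$-invariant probability measure with a density. Let $\eta$ have total mass $\frac12$ and give weight proportional to $j^{-3}$ to $e^{ja}$, $j\ge1$, for some nonzero $a\in\mathfrak a^+$. Then $\nu=\frac12\sum_{k\geq0}\eta^k*m$ is absolutely continuous. However, $f\ge cj^{-3}J_{e^{ja}}$ for all $j$, and $\|J_{e^{ja}}\|_p$ grows exponentially in $j$ for every $p>1$.

### 2.2. Main results II: an explicit exponent for discrete groups

**Theorem 2.4.** *Assume that $\mu$ is finitely supported and $\Gamma$ is discrete. If $\nu$ is absolutely continuous, then $h=\ell$. Conversely, suppose that $h=\ell$.*

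*(i) If $r=1$, then $\nu$ is absolutely continuous with a bounded density.*

*(ii) If $r\ge2$ and $p=\frac{r+1}{r-1}$, there is $C<\infty$ such that $\|f_n\|_{L^p(m)}\le Cn^C$ for all $n\ge1$.*

No geometric assumption is made on $\Gamma$. The proof also shows that one sufficiently likely element forces singularity.

**Corollary 2.5.** *Assume that $\mu$ is finitely supported and $\Gamma$ is discrete. If*
$$\mu^n(\gamma)>\exp\Big(-\frac{2}{r+1}\,\chi\Lambda(\gamma)\Big)$$
*for some $n\ge1$ and $\gamma\in\Gamma$, then $h<\ell$ and $\nu$ is singular.*

In $\mathrm{SL}_d(\mathbb R)$, the threshold is $\prod_{i<j}|z_j/z_i|^{2/d}$, where $z_1,\dots,z_d$ are the eigenvalues of $\gamma$ in decreasing order of modulus.

Kim and Zimmer [KZ] proved that $\nu$ is singular when $r=1$, $\mu$ has a finite first moment, and $\Gamma$ is discrete of infinite covolume. Combined with Theorem 2.4(i), this gives the following.

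**Corollary 2.6.** *If $r=1$, $\mu$ is finitely supported and $\Gamma$ is discrete of infinite covolume, then $h<\ell$.*

This includes geometrically infinite Kleinian groups. Their critical exponent is maximal, so the strict inequality does not follow from orbit growth alone.

### 2.3. Questions left open

Theorem 2.1 concerns the full flag variety. We do not prove its analogue for a measure that is absolutely continuous only on a partial flag variety, nor for general self-affine measures. In those settings the images of a ball include thin ellipsoids in all directions, and Besicovitch sets obstruct our covering argument.

In higher rank, Theorem 2.4 gives a polynomial bound rather than a uniform one. We expect more.

**Conjecture 2.7.** *Let $\mu$ be finitely supported, $\Gamma$ discrete and $r\ge2$. If $h=\ell$, then $\nu$ is absolutely continuous and $f\in L^p$ for every $p<\frac{r+1}{r-1}$.*

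### 2.4. Comparison with earlier work

*Polymers.* Junk [J1] proved that weak disorder implies an $L^{1+\delta}$ bound for directed polymers in a bounded environment. Berger, Legrand, Poudevigne-Auboiron and Sabot [BLPS] carried this over to a non-directed polymer in a dependent environment. They stop the partition function at a threshold, control the overshoot, and use a renewal formula to bound a moment by a fraction of itself.

Our proof of Theorem 2.1 follows this plan, with the modulus of absolute continuity in place of the moment. The extra step is to convert a stopping event in path space into a subset of $B$ of controlled Lebesgue measure.

The exponent in Theorem 2.4 is $1+2/(r-1)$. It matches the lower bound $1+2/d$ found by Junk [J2] in transverse dimension $d$. Conjecture 2.7 is modelled on the equivalence of strong and very strong disorder proved by Junk and Lacoin [JL]. Our entropy estimate is a version of the rare stretch argument of Giacomin and Toninelli [GiT].

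*Densities and maximal functions.* The closest result to Theorem 2.1 is [KK]. For similarities, all images of a ball are balls. In higher rank they are boxes in a nilpotent group, with unbounded eccentricity. We handle them with iterated one-dimensional maximal operators, a device familiar from the theory of Poisson integrals on symmetric spaces (see [Sjö, Chr]). The self-improvement itself is related to the reverse Hölder inequality for $A_\infty$ weights [CF].

*Discrete groups.* The equivalence between maximal entropy and absolute continuity is known for convex cocompact groups [BHM] and for geometrically finite groups [GeT]. Those proofs rely on multiplicativity estimates for the Green function, which we do not need.

Singularity has recently been proved for cocompact Fuchsian groups [Bén, KT] and for further hyperbolic lattices [Bog]. It is also known for subgroups of infinite covolume when $G$ has property (T) [KZ, LTV]. Corollary 2.5 applies in addition to higher-rank lattices, but only to the walks satisfying its hypothesis.

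### 2.5. Organisation of the paper

- Section 3 collects facts on random matrix products and two lemmas. It is needed only for Theorem 2.4 and its corollaries.
- Section 4 proves Theorem 2.1, assuming one geometric claim.
- Section 5 proves that claim and Proposition 2.2.
- Section 6 proves Theorem 2.4 and Corollary 2.5.

## 3. Preliminary material

Constants $C,c>0$ may change from line to line. They depend only on $G$ and $\mu$ unless stated otherwise. We fix a Weyl-invariant Euclidean norm on $\mathfrak a$, so that $|\sigma(g,y)|\le|\kappa(g)|$ and $|\kappa(gg')-\kappa(g)|\le|\kappa(g')|$. We also use $\chi\kappa(g^k)\ge k\,\chi\Lambda(g)$.

### 3.1. Random matrix products

**Theorem A.** *Let $\mu$ be finitely supported, with $\Gamma$ Zariski dense.*

*(a) We have $\lambda\ne0$, and $\kappa(g_n)/n\to\lambda$ almost surely. There is a continuous $\psi:B\to\mathfrak a$ such that $\mathbb E[\sigma(\gamma_1,y)+\psi(\gamma_1y)]=\lambda+\psi(y)$ for all $y\in B$.*

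*(b) For all $g\in G$ and $s\ge0$, we have $\nu\{y:|\kappa(g)-\sigma(g,y)|>s\}\le Ce^{-cs}$.*

*(c) There is a finite subset $S$ of the semigroup generated by $\operatorname{supp}\mu$ such that, for every $g\in G$, some $s\in S$ satisfies $|\Lambda(gs)-\kappa(g)|\le C$.*

*(d) For all $n$ and $\gamma$, we have $\mu^n(\gamma)\le Ce^{-cn}$.*

For (a), see [BQ1, Chapters 10–13]. Item (b) is Guivarc'h's regularity theorem [BQ1, Theorem 14.1], applied to the fundamental proximal representations. Item (c) is due to Abels, Margulis and Soifer [AMS]; see also [Ben]. Item (d) follows from the non-amenability of $\Gamma$ [DG].

### 3.2. Counting elements of a discrete group

**Lemma 3.1.** *Let $\Gamma$ be discrete, let $D\subset\mathfrak a$ be a unit cube and let $a\in D$. Then*
$$\sup_{x\in B}\sum_{\gamma\in\Gamma:\,\kappa(\gamma)\in D}e^{-\chi\kappa(\gamma)}J_\gamma(x)\le C,\qquad \#\{\gamma\in\Gamma:\kappa(\gamma)\in D\}\le Ce^{\chi(a)}.$$

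*Proof.* Choose a bounded neighbourhood $O$ of the identity whose translates $\gamma O$ are disjoint. For $u\in O$, the functions $J_{\gamma u}$ and $J_\gamma$ are uniformly comparable. The sum is therefore at most
$$Ce^{-\chi(a)}\int_{|\kappa(g)-a|\le C}J_g(x)\,dg.$$
The domain of integration is left-$K$-invariant, and $\int_KJ_{kg}(x)\,dk=1$. So the integral equals the Haar measure of the domain, which is at most $Ce^{\chi(a)}$. Integrating the first bound over $x$ gives the second. ∎

### 3.3. Entropy at a stopping time

Write $H$ for Shannon entropy. The next lemma is a form of a known Abramov-type identity (see [For]).

**Lemma 3.2.** *If $\mu$ is finitely supported and $T$ is an integrable stopping time, then $h\,\mathbb E[T]\le H(g_T)$.*

*Proof.* Since $\mu(\gamma)\gamma\nu\le\nu$, we have $c(\gamma_1,X_1)\le-\log\mu(\gamma_1)$. Also $\mathbb E[e^{-c(\gamma_1,X_1)}]\le1$. Hence $c(\gamma_1,X_1)$ is integrable.

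The chain rule gives $c(g_T,X_T)=\sum_{k\le T}c(\gamma_k,X_k)$. The event $\{T\ge k\}$ is independent of $(\gamma_k,X_k)$, so this sum has expectation $h\,\mathbb E[T]$.

Let $\eta$ be the law of $g_T$. Formula (1.1) at time $T$ gives $\nu=\sum_g\eta(g)\,g\nu$. Thus $c(g_T,X_T)\le-\log\eta(g_T)$ almost surely, and we take expectations. ∎

## 4. Proof of Theorem 2.1: main steps

Assume that $\nu$ is absolutely continuous, and define
$$\omega(\varepsilon)=\sup\{\nu(E):m(E)\le\varepsilon\}.$$
Then $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. Since $\mu$ has compact support, there is $L\ge1$ such that
$$m(\gamma^{-1}E)\le L\,m(E)\qquad\text{for all Borel }E\text{ and all }\gamma\in\operatorname{supp}\mu.\tag{4.1}$$
Fix $\varepsilon_0\in(0,1)$ with $\omega(L\varepsilon_0)\le1/4$.

### 4.1. Step 1. Stopping and overshoot

Let $m(E)\le\varepsilon_0$. By (1.1),
$$M_n:=\nu(g_n^{-1}E)=\mathbb P(X\in E\mid\mathcal F_n).$$
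So $(M_n)$ is a bounded martingale, and it converges almost surely to $\mathbf 1_{\{X\in E\}}$. Define
$$\tau=\inf\{n\ge1:m(g_n^{-1}E)>\varepsilon_0\}.$$

On $\{\tau=\infty\}$ we have $M_n\le1/4$ for all $n$, so $X\notin E$ almost surely on this event. On $\{\tau<\infty\}$, applying (4.1) to $g_{\tau-1}^{-1}E$ bounds the overshoot: $m(g_\tau^{-1}E)\le L\varepsilon_0$. Hence $M_\tau\le1/4$, and
$$\nu(E)=\mathbb E[M_\tau\mathbf 1_{\{\tau<\infty\}}]\le\tfrac14\,\mathbb P(\tau<\infty).\tag{4.2}$$

### 4.2. Step 2. Bounding the probability of stopping

We use the following claim, proved in Section 5. It does not involve $\mu$.

**Claim 4.1.** *For every $\varepsilon\in(0,1)$ there is $\Phi>3$ with the following property. Every Borel set $E\subset B$ admits a Borel set $E^*\subset B$ such that $m(E^*)\le\Phi\,m(E)$ and, for all $g\in G$,*
$$m(g^{-1}E)>\varepsilon\quad\Longrightarrow\quad m(g^{-1}E^*)\ge1-\varepsilon.$$

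Apply the claim with $\varepsilon=\varepsilon_0$. On $\{\tau<\infty\}$, the complement of $g_\tau^{-1}E^*$ has $m$-measure at most $\varepsilon_0$. Its $\nu$-measure is therefore at most $1/4$. The renewal formula at time $\tau$ gives
$$\nu(E^*)\ge\mathbb E[\nu(g_\tau^{-1}E^*)\mathbf 1_{\{\tau<\infty\}}]\ge\tfrac34\,\mathbb P(\tau<\infty).\tag{4.3}$$

### 4.3. Step 3. Closing the inequality

By (4.2) and (4.3), we have $\nu(E)\le\frac13\nu(E^*)$. Taking the supremum over $E$ yields
$$\omega(\varepsilon)\le\tfrac13\,\omega(\Phi\varepsilon)\qquad\text{for }\varepsilon\le\varepsilon_0.$$
Iterating, $\omega(\varepsilon)\le3^{-k-1}$ whenever $\varepsilon\le\varepsilon_0\Phi^{-k}$ with $k\geq 0$. Therefore $\omega(\varepsilon)\le(\varepsilon/\varepsilon_0)^\theta$ for all $\varepsilon>0$, where $\theta=\log3/\log\Phi\in(0,1)$.

Finally, take $E=\{f>t\}$. Then $t\,m(E)\le\nu(E)\le Cm(E)^\theta$, so
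$$m(f>t)\le Ct^{-1/(1-\theta)}.$$
Thus $f\in L^p$ for every $p<1/(1-\theta)$. ∎

## 5. Proof of Theorem 2.1: the technical step, Claim 4.1

### 5.1. Boxes in the open cell

Let $U$ be the unipotent subgroup opposite to $N$, with Haar measure $|\cdot|$. Let $o\in B$ be the coset $P$. The map $u\mapsto uo$ identifies $U$ with an open subset of $B$ of full measure. In this chart, $m$ has a continuous positive density.

Choose a basis $Y_1,\dots,Y_D$ of the Lie algebra of $U$, with $Y_j$ in the root space of $-\alpha_j$ and the positive roots $\alpha_j$ ordered by height. The map
$$(t_1,\dots,t_D)\longmapsto\exp(t_1Y_1)\cdots\exp(t_DY_D)$$
is a diffeomorphism onto $U$ carrying Lebesgue measure to Haar measure. Let $Q_R$ be the image of $[-R,R]^D$.

For $a\in\mathfrak a^+$, write $v^a=e^ave^{-a}$. This automorphism of $U$ multiplies the coordinate $t_j$ by $e^{-\alpha_j(a)}\le1$. So $Q_R^a$ is the image of a centred box, and $Q_R^a\subset Q_R$.

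For a Borel function $\varphi\ge0$ on $U$, set
$$\mathcal M_j\varphi(u)=\sup_{s>0}\frac1{2s}\int_{-s}^s\varphi(u\exp(tY_j))\,dt,\qquad\mathcal M=\mathcal M_1\cdots\mathcal M_D.$$
Each $\mathcal M_j$ is bounded on $L^2(U)$, by the Hardy–Littlewood theorem on the cosets of $\exp(\mathbb RY_j)$. Hence $\mathcal M$ is bounded too. Integrating successively in $t_D,\dots,t_1$ gives
$$\frac1{|Q_R^a|}\int_{Q_R^a}\varphi(uv)\,dv\le\mathcal M\varphi(u)\qquad(R>0,\ a\in\mathfrak a^+).\tag{5.1}$$

### 5.2. A decomposition of the group

**Lemma 5.1.** *There are a finite set $K_0\subset K$ and compact sets $\Omega\subset U$, $\Omega'\subset G$ such that every $g\in G$ can be written*
$$g=k\,u\,e^a\,z,\qquad k\in K_0,\ u\in\Omega,\ a\in\mathfrak a^+,\ z\in\Omega'.$$

*Proof.* The set $UP$ is open and contains the identity. By compactness, $K\subset K_0\,\Omega\,P_0$ for some finite $K_0\subset K$ and compact sets $\Omega\subset U$, $P_0\subset P$.

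Write $g=k_1e^ak_2$ with $a=\kappa(g)$, and $k_1=kup$ accordingly. Put $z=(e^{-a}pe^a)k_2$. Conjugation by $e^{-a}$ fixes $MA$ and does not expand $N$, so $z$ stays in a fixed compact set. ∎

### 5.3. Proof of Claim 4.1

Constants in this subsection depend only on $G$ and $\varepsilon$. Choose $L_1\geq1$ such that all $z\in\Omega'$ and their inverses distort $m$ by a factor of at most $L_1$. Then choose $R$ and $R'$ with
$$m(Q_Ro)\ge1-\frac{\varepsilon}{2L_1},\qquad Q_R^{-1}Q_R\subset Q_{R'}.$$
Given $E$ and $k\in K_0$, let $E_k=\{w\in\Omega Q_R:kwo\in E\}$. As $\Omega Q_R$ is compact, $|E_k|\le C\,m(E)$.

Suppose that $g=kue^az$ satisfies $m(g^{-1}E)>\varepsilon$. Then $m((kue^a)^{-1}E)>\varepsilon/L_1$. Consequently the set
$$V=\{v\in Q_R:kue^avo\in E\}$$
satisfies $m(Vo)\ge\varepsilon/(2L_1)$, and so $|V|\ge c_1$ for a constant $c_1>0$.

Since $e^avo=v^ao$, we have $uV^a\subset E_k$. For every $v_0\in Q_R$, the set $uv_0^aQ_{R'}^a$ contains $uV^a$. By (5.1),
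$$\mathcal M\mathbf 1_{E_k}(uv_0^a)\ge\frac{|V|}{|Q_{R'}|}\ge c_2:=\frac{c_1}{|Q_{R'}|}.\tag{5.2}$$

We therefore define
$$E^*=\bigcup_{k\in K_0}\big\{kwo:\ w\in\Omega Q_R,\ \mathcal M\mathbf 1_{E_k}(w)\ge c_2\big\}.$$
This set does not depend on $g$. The $L^2$ bound for $\mathcal M$ and Chebyshev's inequality give
$$m(E^*)\le Cc_2^{-2}\sum_{k\in K_0}|E_k|\le\Phi\,m(E)$$
for a constant $\Phi$, which we may take larger than $3$.

By (5.2), the set $(kue^a)^{-1}E^*$ contains $Q_Ro$. Applying $z^{-1}$, we find that the complement of $g^{-1}E^*$ has measure at most $\varepsilon/2$. This proves the claim, and with it Theorem 2.1. ∎

### 5.4. Proof of Proposition 2.2

Choose a cube $Q=[-R,R]^d$ with $S_iQ\subset Q$ for all $i$. Let $m$ be normalised Lebesgue measure on $Q$, and let $g_n$ be the composition of $n$ random maps with weights $(p_i)$. Then (1.1) holds with $X=\lim_n g_n(0)$, and (4.1) holds with $L=\max_i|\det A_i|^{-1}$.

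For any composition $g$ of the $S_i$, the number $m(g^{-1}E)$ is the relative measure of $E$ in the axis-parallel box $gQ$. Let $E^*$ be the union of the boxes $gQ$ in which this relative measure exceeds $\varepsilon$. The strong maximal operator is bounded on $L^2(\mathbb R^d)$, so $m(E^*)\le C\varepsilon^{-2}m(E)$.

Claim 4.1 thus holds for these maps $g$. Section 4 uses nothing else, and the proposition follows. ∎

## 6. Proof of Theorem 2.4

From now on, $\mu$ is finitely supported and $\Gamma$ is discrete.

If $\nu$ is absolutely continuous, then
$$c(\gamma_1,X_1)=\chi\sigma(\gamma_1,X_1)+\log f(X_1)-\log f(X).$$
By Theorem 2.1, $\log f$ is $\nu$-integrable. Taking expectations gives $h=\ell$, which is the first assertion.

For the converse, we introduce the point-to-point partition function
$$Z_n(\gamma)=\mu^n(\gamma)\,e^{\chi\kappa(\gamma)}.$$

### 6.1. Waiting for a favourable block

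The next estimate shows that large values of $Z_n$ lower the entropy, unless they are very rare.

**Proposition 6.1.** *Let $n\ge1$ and $t>0$, and suppose that $q:=\mathbb P(Z_n(g_n)\ge t)$ is positive. Then*
$$\frac nq\,(\ell-h)\ \ge\ \log t-\frac{r-1}{2}\log\frac1q-2r\log n-C,$$
*where $C$ does not depend on $n$ or $t$.*

*Proof.* Cut the walk into blocks $\beta_i=\gamma_{(i-1)n+1}\cdots\gamma_{in}$, and let $\tau$ be the first $i$ with $Z_n(\beta_i)\ge t$. Then $\tau$ is geometric with mean $1/q$. Put
$$\mathsf N=n/q,\qquad b=\beta_\tau,\qquad w=\beta_1\cdots\beta_{\tau-1},\qquad\tilde w=\beta_{\tau-1}\cdots\beta_1.$$
The elements $w$ and $\tilde w$ have the same law, and both are independent of $b$. Lemma 3.2 with $T=n\tau$ gives
$$\mathsf Nh\le H(wb)\le H(w)+H(b).\tag{6.1}$$

*Step 1: the Cartan projections of $w$ and $b$.* Let $Y$ have law $\nu$ and be independent of the walk. Set $Y_i=\beta_i\cdots\beta_1Y$, which also has law $\nu$. By Theorem A(a),
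$$R_i=\sigma(\beta_i\cdots\beta_1,Y)-in\lambda+\psi(Y_i)-\psi(Y)$$
is a martingale. Each increment is bounded by $Cn$. It also has conditional variance at most $Cn$, being a sum of $n$ bounded martingale differences. Optional stopping gives $\mathbb E[R_\tau]=0$ and $\mathbb E|R_\tau|^2\le C\mathsf N$. By the cocycle identity,
$$\sigma(b,\tilde wY)+\sigma(\tilde w,Y)=n\tau\lambda+R_\tau+O(1).\tag{6.2}$$

We now replace $\sigma$ by $\kappa$ in both terms. Since $Y$ is independent of $\tilde w$, Theorem A(b) gives
$$\mathbb E|\kappa(\tilde w)-\sigma(\tilde w,Y)|\le C.$$
For the other term, note that every Borel set $A\subset B$ satisfies
$$\mathbb P(\tilde wY\in A)=\sum_{i\ge0}q\,\mathbb P(\tau>i,\,Y_i\in A)\le\sum_{i\ge0}q(1-q)^{i/2}\nu(A)^{1/2}\le2\nu(A)^{1/2}.$$
As $b$ is independent of $\tilde wY$, Theorem A(b) then gives
$$\mathbb E|\kappa(b)-\sigma(b,\tilde wY)|\le C.$$

Applying $\chi$ to (6.2) and taking expectations, we obtain
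$$\mathbb E[\chi\kappa(w)]+\mathbb E[\chi\kappa(b)]\le\mathsf N\ell+C.\tag{6.3}$$

Choose orthonormal coordinates on $\mathfrak a$ whose first axis is spanned by $\lambda$, and write $\kappa=(\kappa_1,\dots,\kappa_r)$. Since $|\sigma(b,\cdot)|\le Cn$, equation (6.2) also yields
$$\mathbb E|\kappa_1(w)|\le C\mathsf N,\qquad\mathbb E|\kappa_j(w)|\le C(\sqrt{\mathsf N}+n)\le Cn\sqrt{\mathsf N}\quad(j\ge2).\tag{6.4}$$

*Step 2: the entropies of $w$ and $b$.* An integer-valued random variable $\xi$ satisfies $H(\xi)\le\log(1+\mathbb E|\xi|)+C$, by comparison with a two-sided geometric law. We specify $w$ by first giving the integer parts of the $\kappa_j(w)$, and then giving $w$ among the elements counted in Lemma 3.1. By (6.4),
$$H(w)\le\mathbb E[\chi\kappa(w)]+\frac{r+1}2\log\mathsf N+(r-1)\log n+C.\tag{6.5}$$

The law of $b$ is $\mu^n/q$ restricted to $\{Z_n\ge t\}$. On that set, $\mu^n(\gamma)\ge te^{-\chi\kappa(\gamma)}$. Hence
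$$H(b)\le\mathbb E[\chi\kappa(b)]+\log q-\log t.\tag{6.6}$$

*Step 3: conclusion.* Insert (6.5) and (6.6) into (6.1), and use (6.3) together with $\mathsf N=n/q$. This gives
$$\mathsf Nh\le\mathsf N\ell+\frac{r-1}2\log\frac1q+\frac{3r-1}{2}\log n-\log t+C,$$
which implies the proposition. ∎

### 6.2. Higher rank

Assume that $h=\ell$ and $r\ge2$. Put $s=2/(r-1)$, so that $p=1+s$. Proposition 6.1 gives
$$\mathbb P(Z_n(g_n)\ge t)\le Cn^{2rs}\,t^{-s}.$$
Since $Z_n(g_n)\le e^{Cn}$, integrating this tail bound yields
$$\sum_\gamma\mu^n(\gamma)^p\,e^{s\chi\kappa(\gamma)}=\mathbb E[Z_n(g_n)^s]\le Cn^{2rs+1}.\tag{6.7}$$

Write $f_n=\sum_\gamma Z_n(\gamma)\,e^{-\chi\kappa(\gamma)}J_\gamma$, with the sum taken over $\operatorname{supp}\mu^n$. The Cartan projections of these elements lie in at most $Cn^r$ unit cubes. By Lemma 3.1, the weights $e^{-\chi\kappa(\gamma)}J_\gamma(x)$ sum to at most $Cn^r$. Hölder's inequality therefore gives
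$$f_n^p\le(Cn^r)^s\sum_\gamma Z_n(\gamma)^p\,e^{-\chi\kappa(\gamma)}J_\gamma.$$
Integrating over $B$ and using (6.7) proves Theorem 2.4(ii). ∎

### 6.3. Rank one

Assume that $h=\ell$ and $r=1$. The term $\log(1/q)$ now disappears from Proposition 6.1. Taking $t=Z_n(\gamma)$, we obtain
$$\mu^n(\gamma)\le Cn^2e^{-\chi\kappa(\gamma)}\qquad\text{for all }n\ge1\text{ and }\gamma\in\Gamma.\tag{6.8}$$

Let $F(\gamma)$ be the probability that $g_n=\gamma$ for some $n\ge0$. Use (6.8) for $n\le C_1(1+\chi\kappa(\gamma))$, with $C_1$ large, and Theorem A(d) for larger $n$. Summing over $n$ gives
$$F(\gamma)\le C(1+\chi\kappa(\gamma))^3e^{-\chi\kappa(\gamma)}.\tag{6.9}$$

We next remove the polynomial factor. The strong Markov property gives $F(\gamma\gamma')\ge F(\gamma)F(\gamma')$. Given $\gamma$, choose $s\in S$ as in Theorem A(c). Apply (6.9) to $(\gamma s)^k$, take $k$-th roots and let $k\to\infty$. We get
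$$F(\gamma)F(s)\le e^{-\chi\Lambda(\gamma s)}\le Ce^{-\chi\kappa(\gamma)}.$$
The set $S$ is finite and $F$ is positive on it. Hence $F(\gamma)\le Ce^{-\chi\kappa(\gamma)}$ for all $\gamma\in\Gamma$.

Let $T_R$ be the first time at which $\chi\kappa(g_n)\ge R$. It is almost surely finite by Theorem A(a), and $\chi\kappa(g_{T_R})\in[R,R+C]$. The measure $\mathbb E[g_{T_R}m]$ therefore has density at most
$$\sum_{\gamma:\ \chi\kappa(\gamma)\in[R,R+C]}F(\gamma)J_\gamma\le C.$$
Here we used Lemma 3.1 and the fact that $\mathfrak a$ is one-dimensional.

As $R\to\infty$, these measures converge weakly to $\nu$. Hence $\nu\le Cm$, which proves Theorem 2.4(i). ∎

### 6.4. Proof of Corollary 2.5

Suppose that $h=\ell$. For all $k\ge1$, we have $\mu^{nk}(\gamma^k)\ge\mu^n(\gamma)^k$ and $\chi\kappa(\gamma^k)\ge k\chi\Lambda(\gamma)$.

If $r\ge2$, keep only the term $\gamma^k$ in (6.7) at time $nk$, and let $k\to\infty$. This gives $\mu^n(\gamma)^pe^{s\chi\Lambda(\gamma)}\le1$, where $s/p=2/(r+1)$. If $r=1$, the same argument applied to (6.8) gives $\mu^n(\gamma)e^{\chi\Lambda(\gamma)}\le1$.

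In both cases the hypothesis is contradicted, so $h<\ell$. By the first assertion of Theorem 2.4, $\nu$ is not absolutely continuous, and it is therefore singular. ∎
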